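\documentclass{amsart}

\title[The growth of syzygies]{The growth of syzygies over braided Hopf algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\YD}{{}_J^J\mathcal{YD}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Hur}{\operatorname{Hur}}

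\begin{document}

\begin{abstract}
We prove that in characteristic zero the Betti numbers of a Nichols algebra over any group grow, on the exponential scale, no faster than the algebra. This is a case of a bound for all connected graded braided Hopf algebras. Consequently the Hilbert series of such a Nichols algebra has no zero in the disc $|t|<1/\gamma$, where $\gamma$ is its growth rate. Applied to quantum shuffle algebras, the bound determines the exponential growth rate of the cohomology of every Hurwitz space, and gives the upper bound in Malle's conjecture over $\bF_q(T)$, up to $X^\epsilon$, in the explicit range $q\geq(|G|-1)^2$, $\gcd(q,|G|)=1$.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

Nichols algebras play for pointed Hopf algebras the role that $U(\mathfrak n)$ plays in Lie theory; see \cite{AS}. It is natural to ask which theorems on $U(\mathfrak n)$ or $U_q^-$ survive when the Cartan matrix is replaced by an arbitrary braiding. Masuoka \cite{M} showed that the theorem of Kashiwara and Nakashima on integrable modules over $q$-boson algebras does. There, a Nichols algebra $R$ is studied as a Verma module. In this paper we take the tensor powers of a Verma module structure on $R$, and use them to bound all syzygies of the trivial module.

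For a connected graded algebra $R=\bigoplus_{n\geq0}R(n)$ over a field $k$, with finite-dimensional components, set
\[
 h_R(t)=\sum_n\dim R(n)\,t^n,\qquad
 \gamma=\max\{1,\ \limsup_n(\dim R(n))^{1/n}\},
\]
and let $\beta_{j,n}=\dim\Tor^R_j(k,k)(n)$. Thus $\beta_{1,n}$ counts generators of degree $n$, $\beta_{2,n}$ counts relations, and so on. In general the $\beta_{j,n}$ grow much faster than $R$. They already grow exponentially for the three-dimensional algebra $k\langle x,y\rangle/(x,y)^2$. For the enveloping algebra of a graded Lie algebra this cannot happen, because the Chevalley--Eilenberg complex is no larger than the algebra. For Nichols algebras of diagonal type, the PBW bases of Kharchenko \cite{Kh} serve as a substitute. For a non-diagonal braiding neither tool is available, and the bar complex proves convergence of $\sum\beta_{j,n}t^n$ only while $h_R(t)<2$.

Our main result gives the bound that Lie theory predicts. Let $J$ be a Hopf algebra with bijective antipode, and let $R$ be a connected graded Hopf algebra in the category $\YD$ of Yetter--Drinfeld modules. We attach to $R$ a second growth rate $\kappa\geq1$, which measures the simple objects occurring in tensor products of its components, counted \emph{without} multiplicity; see Definition \ref{def:kappa}.

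\begin{theorem}\label{thm:intro}
Suppose that $k$ has characteristic zero, and that $\gamma,\kappa$ are finite. For every $\epsilon>0$ there is a constant $C$ such that
\[
 \beta_{j,n}\leq C\,(1+\epsilon)^n\,\kappa^{\,j}\max\{\gamma,\kappa\}^{\,n-j}
 \qquad(0\leq j\leq n).
\]
If $J$ is finite-dimensional, or if $R$ is a pre-Nichols algebra or the quantum shuffle algebra of a finite-dimensional Yetter--Drinfeld module over any group, then
\[
 \beta_{j,n}\leq C\,(1+\epsilon)^n\,\gamma^{\,n-j}.
\]
\end{theorem}

Neither $\gamma$ nor $\kappa$ can be dispensed with; see Remark \ref{rem:sharp}. In the last two cases of the theorem we deduce that $h_R$ has no zero for $|t|<1/\gamma$, and that $R$ satisfies a numerical form of the PBW theorem; see Corollary \ref{cor:zeros}. Earlier finiteness results for the cohomology of Nichols algebras, such as \cite{MPSW} and \cite{AAPW}, prove more, namely finite generation. They concern finite-dimensional algebras of diagonal type, and rest on their classification and presentations. No classification or presentation is used here.

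Ellenberg, Tran and Westerland \cite{ETW} identified the cohomology of braid groups with the syzygies of quantum shuffle algebras; see also \cite{KS}. Through this identification, Theorem \ref{thm:intro} applies to Hurwitz spaces. Let $G$ be a finite group, and let $D\subset G$ be a non-empty subset stable under conjugation, with $d$ elements. Let $b_j(n)$ be the $j$-th rational Betti number of the space $\Hur_n$ of marked $G$-covers of the disc with $n$ branch points and local monodromy in $D$.

\begin{theorem}\label{thm:hurintro}
We have $b_j(n)\leq d^{\,j}e^{o(n)}$ uniformly in $j$, and
\[
 \lim_{n\to\infty}\Big(\sum_j b_j(n)\Big)^{1/n}=d .
\]
\end{theorem}

The standard cell decomposition gives $b_j(n)\leq\binom{n-1}{j}d^{\,n}$. A bound polynomial in $n$ and exponential in $j$ is proved in \cite{ETW}, and gives the upper bound in Malle's conjecture over $\bF_q(T)$ for $q$ sufficiently large in terms of $G$. To our knowledge, the optimal base $d$ was not known. It has two arithmetic consequences; see Corollary \ref{cor:count}. First, Malle's upper bound holds, up to $X^\epsilon$, for all $q\geq(|G|-1)^2$ prime to $|G|$. Second, homological stability in a linear range, as in \cite{EVW} and \cite{LL}, controls the number of $\bF_q$-points as soon as $q>d^2$, \emph{whatever the slope of that range}.

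The proof of Theorem \ref{thm:intro} is short. The augmentation ideal $W$ of $R$ is a Yetter--Drinfeld module over the bosonization of $R$. Hence the braid group acts on $W^{\otimes j}$, and $\Tor_j^R(k,k)$ is a subquotient on which it acts by the sign. We group the factors into long blocks, and replace each block by the sum of its composition factors. The braid group then acts on the multiplicity spaces by permutations, so that by Schur--Weyl duality they contribute only a polynomial factor.

Several ingredients are known. The sign action is a form of the braided commutativity of cohomology \cite{MPSW}. The simple modules that we use are those of Radford and Schneider \cite{RS}. The idea of playing an exponential bound against the representation theory of symmetric groups goes back to Regev \cite{Re}; for a recent use in braided categories, see \cite{EP}. We should also say what is not proved. We do not treat positive characteristic, we do not replace $(1+\epsilon)^n$ by a polynomial, and we do not prove the finite generation conjectured by Etingof and Ostrik \cite{EO} for finite-dimensional $R$.

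Sections 1, 2 contain preliminary results on graded Yetter--Drinfeld modules and on braid group actions. Theorem \ref{thm:intro} is proved in Section 3, and the applications to braid groups are given in Section 4.

\section{Preliminaries on graded Yetter--Drinfeld modules}

The base field $k$ has characteristic zero. Since Betti numbers are unchanged by field extension, we take $k$ to be algebraically closed.

\subsection{}
A graded vector space will mean a space $M=\bigoplus_{n\geq0}M(n)$ with finite-dimensional components. We write $h_M(t)=\sum_n\dim M(n)t^n$, and we let $M[e]$ denote $M$ with all degrees raised by $e\geq0$.

Fix a Hopf algebra $J$ with bijective antipode, and a graded Hopf algebra $R$ in $\YD$ with $R(0)=k$. Let $\cA=R\# J$ be the bosonization. This is an ordinary Hopf algebra with bijective antipode $\cS$. It is graded by $\cA(n)=R(n)\otimes J$, where the components may be infinite-dimensional. Let $\pi:\cA\to J$ be the projection onto degree zero. We write $\alpha\mapsto\alpha_1\otimes\alpha_2$ for the coproduct of $\cA$.

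Let $\cO$ be the category of graded vector spaces $M$ with a Yetter--Drinfeld module structure over $\cA$, such that the action and the coaction
\[
 \cA\otimes M\to M,\qquad \theta:M\to\cA\otimes M,\quad\theta(x)=x_{\cA}\otimes x_M
\]
preserve total degree. Morphisms preserve degree. The category $\cO$ is abelian, has an exact tensor product, and is braided by
\begin{equation}\label{eq:braiding}
 c(x\otimes y)=x_{\cA}\,y\otimes x_M .
\end{equation}
This braiding preserves total degree, although it moves degree from one factor to the other.

For $M\in\cO$, each $M(n)$ is an object of $\YD$ through the restricted action and the coaction $(\pi\otimes\mathrm{id})\theta$. The functor $M\mapsto M(n)$ is exact, and
\begin{equation}\label{eq:components}
 (M\otimes M')(n)=\bigoplus_{i}M(i)\otimes M'(n-i)\quad\text{in }\YD .
\end{equation}

\subsection{}
For a finite-dimensional $X\in\YD$, placed in degree zero, the induced module $\Ind X=\cA\otimes_JX$ is an object of $\cO$ with coaction
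\[
 \theta(\alpha\otimes x)=\alpha_1x_J\,\cS(\alpha_3)\otimes(\alpha_2\otimes x_X),
\]
where $x\mapsto x_J\otimes x_X$ is the coaction of $X$. As a left $R$-module it is the free module $R\otimes X$.

In particular $R=\Ind k$ is an object of $\cO$. This is our Verma module. Its components carry their original structure in $\YD$. The counit $R\to k$ is a morphism in $\cO$, and we set
\[
 W=\Ker(R\to k)=\bigoplus_{n>0}R(n)\in\cO .
\]

\begin{lemma}\label{lem:free}
For any graded $\cA$-module $N$ and any $M\in\cO$, the $\cA$-module $M\otimes R\otimes N$ is free over $R$.
\end{lemma}

\begin{proof}
The braiding reduces us to the case $M=k$. The map
\[
 \cA\otimes_JN\to(\cA\otimes_Jk)\otimes N,\qquad
 \alpha\otimes x\mapsto(\alpha_1\otimes1)\otimes\alpha_2x
\]
is $\cA$-linear, and has inverse $(\alpha\otimes1)\otimes x\mapsto\alpha_1\otimes\cS(\alpha_2)x$. Its source is the free $R$-module on $N$.
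\end{proof}

\subsection{}
Suppose that $X$ is simple. The degree zero part of a proper subobject of $\Ind X$ is zero, because $X$ generates $\Ind X$. Hence $\Ind X$ has a unique simple quotient $L(X)$ in $\cO$; cf.\ \cite{RS}. We have, coefficientwise,
\begin{equation}\label{eq:Lbound}
 h_{L(X)}(t)\leq\dim X\cdot h_R(t).
\end{equation}
Objects of $\cO$ need not have finite length, but the following will suffice.

\begin{lemma}\label{lem:filtration}
Let $M\in\cO$ and $E\geq0$. Then $M$ has a finite filtration by subobjects in which every successive quotient is of one of the following two kinds.
\begin{enumerate}
\item It is $L(X)[e]$, where $e\leq E$ and $X$ is a simple subquotient of $M(e)$ in $\YD$.
\item It is concentrated in degrees greater than $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $\sum_{n\leq E}\dim M(n)$. If this number is zero, there is nothing to prove. Otherwise let $e\leq E$ be the lowest degree occurring in $M$, and let $X\subset M(e)$ be a simple subobject in $\YD$. For degree reasons $\theta(X)\subset J\otimes X$. The Yetter--Drinfeld condition then shows that the action map $(\Ind X)[e]\to M$ is a morphism in $\cO$. Its image $M'$ has $L(X)[e]$ as a quotient, with kernel $M''$, say. The induction hypothesis applies to $M''$ and to $M/M'$.
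\end{proof}

\subsection{}
We now introduce the second growth rate.

\begin{definition}\label{def:kappa}
Let $\Sigma(n)$ be the set of isomorphism classes of simple subquotients, in $\YD$, of the objects $R(n_1)\otimes\cdots\otimes R(n_r)$ with $n_i>0$ and $n_1+\cdots+n_r=n$. Set
\[
 s(n)=\sum_{X\in\Sigma(n)}\dim X,\qquad
 \kappa=\max\{1,\ \limsup_n s(n)^{1/n}\}.
\]
For a finite-dimensional $V\in\YD$, we let $\kappa(V)$ be the number defined in the same way from the simple subquotients of $V^{\otimes n}$.
\end{definition}

If each $R(n)$ is a subquotient of $V^{\otimes n}$, then $\kappa\leq\kappa(V)$. This applies to the pre-Nichols algebras of $V$, including the Nichols algebra, and to the quantum shuffle algebra of $V$.

\begin{lemma}\label{lem:kappa}
\begin{enumerate}
\item If $J$ is finite-dimensional, then $\kappa=1$.
\item $\kappa(V)\leq\dim V$ for every finite-dimensional $V\neq0$ in $\YD$.
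\item If $J=kG$, and the group $G$ is generated by the support of $V$, then $\kappa(V)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The category $\YD$ has only finitely many simple objects, since it is the module category of the Drinfeld double.

(2) The dimensions of the composition factors of $V^{\otimes n}$ add up to $(\dim V)^n$.

(3) The support of $V$ is a finite generating set stable under conjugation. Hence the center $Z$ of $G$ has finite index, and $G$ has polynomial growth. Let $X$ be a simple subquotient of $V^{\otimes n}$. By Schur's lemma $Z$ acts on $X$ by a character $\chi$. This is a product of $n$ characters, taken from the finitely many that occur in $V$. Any element $g$ of the support of $X$ is a product of $n$ elements of the support of $V$. So the number of possible pairs $(g,\chi)$ is bounded by a polynomial in $n$.

The object $X$ is induced from its component $X_g$, which is a simple module over the centralizer of $g$. This module is a quotient of the one induced from $\chi$, whose dimension is at most $[G:Z]$. Therefore the dimensions of the $X$ belonging to one pair $(g,\chi)$ add up to at most $[G:Z]^2$.
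\end{proof}

The hypothesis on $G$ in (3) is harmless. Replacing $G$ by the subgroup generated by the support changes neither the braiding of $V$ nor its pre-Nichols and shuffle algebras.

\section{Braid group actions on syzygies}

\subsection{}
Let $B_j$ be the braid group on $j$ strands, with the standard generators $\sigma_1,\dots,\sigma_{j-1}$. For $M\in\cO$, the braiding \eqref{eq:braiding} makes $B_j$ act on $M^{\otimes j}$ by automorphisms in $\cO$. Let $N$ be a graded $\cA$-module. We let $B_j$ act on $W^{\otimes j}\otimes N$ through the first $j$ factors.

\begin{proposition}\label{prop:sign}
The graded space $\Tor_j^R(k,N)$ is isomorphic to a graded subquotient of the $B_j$-module $W^{\otimes j}\otimes N$, on which each $\sigma_i$ acts as $-1$.
\end{proposition}

\begin{proof}
For $j=0$ the assertion is clear, so let $j>0$. Let $K$ be the complex $W\to R$ in $\cO$, with $R$ in homological degree $0$. The counit is a quasi-isomorphism $K\to k$. Hence $F=K^{\otimes j}\otimes N$ gives an exact sequence of $\cA$-modules
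\[
 0\to F_j\to F_{j-1}\to\cdots\to F_0\to N\to0,\qquad F_j=W^{\otimes j}\otimes N .
\]
For $i<j$, each summand of $F_i$ contains a tensor factor $R$. So $F_i$ is free over $R$, by Lemma \ref{lem:free}. The connecting homomorphisms give an isomorphism
\begin{equation}\label{eq:tor}
 \Tor_j^R(k,N)\simeq\Ker\big(k\otimes_RF_j\to k\otimes_RF_{j-1}\big),
\end{equation}
which is natural with respect to $R$-linear chain maps.

Apply the braiding of complexes, with the Koszul sign, to the $i$-th and $(i+1)$-th factors $K$. This gives an $\cA$-linear chain automorphism of $F$. It covers the identity of $N$, because the braiding is natural and is the identity on $k\otimes k$. It therefore acts as the identity on \eqref{eq:tor}. On $F_j$ it equals $-\sigma_i$, since both factors are then in homological degree one.
\end{proof}

\subsection{}
For a finite-dimensional $B_m$-module $U$, let $\mu(U)$ be the multiplicity of the trivial module as a composition factor of $U$. The function $\mu$ is additive on exact sequences. We let $B_m$ act on $(k^w)^{\otimes m}$ through the symmetric group $S_m$, by permuting the factors.

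\begin{lemma}\label{lem:SW}
For every finite-dimensional $B_m$-module $U$ and every $w\geq1$,
\[
 \mu\big(U\otimes(k^w)^{\otimes m}\big)\leq(m+1)^{w^2}\dim U .
\]
\end{lemma}

\begin{proof}
We may suppose that $U$ is simple. Let $P_m$ be the kernel of $B_m\to S_m$. By Clifford's theorem $U$ is semisimple over $P_m$, and its $P_m$-invariants form a $B_m$-submodule. If they are zero, then $U\otimes(k^w)^{\otimes m}$ has no trivial composition factor even over $P_m$.

Otherwise $U$ is a simple $S_m$-module. As the characteristic is zero, the left-hand side is then the multiplicity of $U^*$ in $(k^w)^{\otimes m}$. By Schur--Weyl duality this is a number of semistandard tableaux with $m$ boxes and entries in $\{1,\dots,w\}$. Such a tableau has at most $w$ rows, and is determined by the number of times each entry occurs in each row. So there are at most $(m+1)^{w^2}$ of them.
\end{proof}

The next proposition is the key step. It allows us to count the composition factors of an object without their multiplicities.

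\begin{proposition}\label{prop:key}
Let $M,Y\in\cO$. Suppose that $M$ has a finite filtration by subobjects such that $\gr M$ is a direct summand of $Y^{\oplus w}$. Then
\[
 \mu\big(M^{\otimes m}(n)\big)\leq(m+1)^{w^2}\dim Y^{\otimes m}(n)\qquad(m,n\geq0).
\]
\end{proposition}

\begin{proof}
Let $(M_i)$ be the filtration. Filter $M^{\otimes m}$ by the subobjects
\[
 \sum_{i_1+\cdots+i_m\leq l}M_{i_1}\otimes\cdots\otimes M_{i_m}.
\]
By the naturality of the braiding these are $B_m$-stable, and the associated graded $B_m$-module is $(\gr M)^{\otimes m}$. Again by naturality, the latter is a direct summand of
\[
 (Y^{\oplus w})^{\otimes m}\simeq Y^{\otimes m}\otimes(k^w)^{\otimes m},
\]
on which $B_m$ acts diagonally. Take the components of degree $n$, and apply Lemma \ref{lem:SW} to $U=Y^{\otimes m}(n)$.
\end{proof}

\section{The growth of syzygies}

\subsection{}
We prove a bound with coefficients, of which Theorem \ref{thm:intro} is a special case.

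\begin{theorem}\label{thm:main}
Let $N$ be a graded $\cA$-module, and let $u,t$ be positive real numbers such that
\[
 h_R(t)<\infty,\qquad h_N(t)<\infty,\qquad \kappa t<1,\qquad \kappa ut<1 .
\]
Then
\[
 \sum_{j,n}\dim\Tor_j^R(k,N)(n)\;u^jt^n<\infty .
\]
\end{theorem}

\begin{proof}
We choose in turn a block length $a$, a cut-off $E$, and a multiplicity $w$.

Take $\lambda>\kappa$ with $\lambda t<1$ and $\lambda ut<1$. There is a constant $C_0$ such that $s(e)\leq C_0\lambda^e$ for all $e$. Then
\[
 u^a\,h_R(t)\sum_{e\geq a}s(e)t^e\leq\frac{C_0\,h_R(t)}{1-\lambda t}\,(\lambda ut)^a .
\]
So we can fix an even integer $a>0$ such that
\begin{equation}\label{eq:a}
 u^a\,h_R(t)\sum_{e\geq a}s(e)t^e<\frac14 .
\end{equation}

Set $M=W^{\otimes a}$. This object is concentrated in degrees $\geq a$. By \eqref{eq:components}, every simple subquotient of $M(e)$ belongs to $\Sigma(e)$. Since $h_M(t)=(h_R(t)-1)^a$ is finite, we can fix $E\geq a$ such that
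\begin{equation}\label{eq:E}
 u^a\sum_{n>E}\dim M(n)\,t^n<\frac14 .
\end{equation}

Filter $M$ as in Lemma \ref{lem:filtration}. Let $M_{\infty}$ be the direct sum of the successive quotients of the second kind, and set
\[
 Y=M_{\infty}\oplus\bigoplus_{e=a}^{E}\ \bigoplus_{X\in\Sigma(e)}L(X)[e].
\]
As the filtration is finite, $\gr M$ is a direct summand of $Y^{\oplus w}$ for some $w\geq1$. The series $h_{M_\infty}(t)$ is bounded by the sum in \eqref{eq:E}. Hence \eqref{eq:Lbound}, \eqref{eq:a} and \eqref{eq:E} give
\begin{equation}\label{eq:Y}
 u^a\,h_Y(t)<\frac12 .
\end{equation}

Now write $j=am+r$ with $0\leq r<a$, so that
\[
 W^{\otimes j}\otimes N=M^{\otimes m}\otimes W^{\otimes r}\otimes N .
\]
Let $B_m$ act through the factor $M^{\otimes m}$. The braiding of $M$ with itself is a product of $a^2$ elementary braidings of $W$, and $a$ is even. By Proposition \ref{prop:sign}, therefore, $\Tor_j^R(k,N)$ is a graded subquotient on which $B_m$ acts trivially. Its dimension in each degree is at most the corresponding value of $\mu$. Proposition \ref{prop:key} now gives
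\[
 \sum_n\dim\Tor_j^R(k,N)(n)\,t^n\leq(m+1)^{w^2}\,h_Y(t)^m\,h_W(t)^r\,h_N(t).
\]
Multiply by $u^j$ and sum over $j$. By \eqref{eq:Y}, the result is at most
\[
 h_N(t)\Big(\sum_{r<a}u^rh_W(t)^r\Big)\sum_{m\geq0}\frac{(m+1)^{w^2}}{2^m},
\]
which is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
Put $\omega=\max\{\gamma,\kappa\}$. Theorem \ref{thm:main} applies with $N=k$, $t=1/((1+\epsilon)\omega)$ and $u=\omega/\kappa$. If $C$ is the sum of the series, then
\[
 \beta_{j,n}\leq Cu^{-j}t^{-n}=C(1+\epsilon)^n\kappa^{\,j}\omega^{\,n-j}.
\]
The second assertion follows from Lemma \ref{lem:kappa} and the observation after it.
\end{proof}

\subsection{}
The Hilbert series has a unique expansion
\begin{equation}\label{eq:pbw}
 h_R(t)=\prod_{n>0}(1-t^n)^{-m_n}\qquad(m_n\in\mathbb Z).
\end{equation}
For the enveloping algebra of a graded Lie algebra, $m_n$ is the dimension of the $n$-th component of the Lie algebra. For a general graded algebra, $|m_n|$ can grow exponentially even when the algebra is finite-dimensional.

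\begin{corollary}\label{cor:zeros}
The series $h_R$ has no zero in the disc $|t|<1/\max\{\gamma,\kappa\}$. If $\kappa=1$, then the following hold.
\begin{enumerate}
\item $\max\{1,\limsup_n|m_n|^{1/n}\}=\gamma$.
\item If $R$ has subexponential growth, then so has $\sum_j\beta_{j,n}$. In this case $h_R$ is either a quotient of products of cyclotomic polynomials, up to sign, or has the unit circle as a natural boundary.
\end{enumerate}
\end{corollary}

\begin{proof}
The minimal free resolution of $k$ gives the identity
\[
 h_R(t)\sum_{j,n}(-1)^j\beta_{j,n}t^n=1 .
\]
Both factors converge absolutely in the given disc, by Theorem \ref{thm:main} with $u=1$. So neither vanishes there.

(1) The series $t\,h_R'(t)/h_R(t)$ converges for $|t|<1/\gamma$, and its $n$-th coefficient is $\sum_{e\mid n}e\,m_e$. By M\"obius inversion the left-hand side of (1) is at most $\gamma$. If it were smaller, \eqref{eq:pbw} would converge in a larger disc.

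(2) The first assertion is the case $\gamma=1$ of Theorem \ref{thm:intro}. By the P\'olya--Carlson theorem, $h_R$ is rational or has the unit circle as a natural boundary. In the rational case, Fatou's lemma writes it as a quotient of coprime integer polynomials with constant term $1$. Neither has a root in the open unit disc, so Kronecker's theorem applies to both.
\end{proof}

\begin{remark}\label{rem:sharp}
(1) Let $J=k$, and let $R$ be the ordinary shuffle algebra on $d\geq2$ letters. It is a polynomial algebra on the Lyndon words. Here $\kappa=1$, $\gamma=d$, and $\beta_{1,n}\sim d^n/n$. So $\gamma$ cannot be lowered in Theorem \ref{thm:intro}.

(2) For each $d\geq3$ there is a Hopf algebra whose comodules form a tensor category equivalent to the representations of $SL_2$, with the standard representation corresponding to a comodule of dimension $d$; see \cite{Bi}. The exterior algebra of the standard representation gives, after a twist of the braiding by a sign, a braided Hopf algebra $R$ with $h_R(t)=1+dt+t^2$; cf.\ \cite{Gu}. Here $\gamma=1$ and $\kappa+\kappa^{-1}=d$. The numbers $\beta_{n,n}$ are the coefficients of $1/(1-dt+t^2)$, so they grow like $\kappa^n$, and $h_R(-1/\kappa)=0$. Thus $\kappa$ cannot be lowered either.
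\end{remark}

\section{Cohomology of braid groups and Hurwitz spaces}

\subsection{}
Let $V\neq0$ be a finite-dimensional object of $\YD$. Let $V_-$ be $V$ with its braiding multiplied by $-1$. It is realized by tensoring $V$ with an odd line, in the Yetter--Drinfeld modules over $J\otimes k[\mathbb Z/2]$, and $\kappa(V_-)=\kappa(V)$. Let $R=\bigoplus_nV_-^{\otimes n}$ be the quantum shuffle algebra.

Let $\Conf_n$ be the space of unordered configurations of $n$ points in the affine line. By \cite[Section 4]{ETW}, the Fox--Neuwirth complex of $\Conf_n(\mathbb C)$ with coefficients in $V^{\otimes n}$ is, up to a shift, the degree $n$ part of the bar complex of $R$. With Poincar\'e duality this gives
\begin{equation}\label{eq:ETW}
 H^j(B_n,V^{\otimes n})\simeq\Tor^R_{n-j}(k,k)(n);
\end{equation}
see also \cite[Section 3]{KS}. For this algebra $\gamma=\dim V\geq\kappa$, by Lemma \ref{lem:kappa}. So Theorem \ref{thm:intro} gives the following.

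\begin{theorem}\label{thm:braid}
For every $\epsilon>0$ there is a constant $C$ such that
\[
 \dim H^j(B_n,V^{\otimes n})\leq C(1+\epsilon)^n\,\kappa(V)^{n-j}(\dim V)^j
\]
for all $j,n$. In particular, $\sum_j\dim H^j(B_n,V^{\otimes n})\leq(\dim V)^ne^{o(n)}$. If $V$ is a Yetter--Drinfeld module over a group or over a finite-dimensional Hopf algebra, the factor $\kappa(V)^{n-j}$ may be omitted.
\end{theorem}

\subsection{}
Let $G$, $D$, $d$ be as in the Introduction. The space $\Hur_n$ is the covering of $\Conf_n(\mathbb C)$ given by the $B_n$-set $D^n$, on which $\sigma_i$ replaces $(g_i,g_{i+1})$ by $(g_ig_{i+1}g_i^{-1},g_i)$. Therefore $b_j(n)=\dim H^j(B_n,V^{\otimes n})$, where $V=kD$ is the evident Yetter--Drinfeld module over $G$.

\begin{proof}[Proof of Theorem \ref{thm:hurintro}]
The upper bounds follow from Theorem \ref{thm:braid}. For the lower bound we may suppose $d\geq2$ and $n\geq3$. We compute an Euler characteristic.

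Let $Z$ be the center of $B_n$, and put $\overline B=B_n/Z$. The generator of $Z$ conjugates all entries of a tuple by their product $p=g_1\cdots g_n$. So it acts with finite order, and $U=(V^{\otimes n})^Z$ has dimension at least $d^n/|G|$. The homomorphism $B_n\to\mathbb Z$ is non-zero on $Z$, so the central extension splits rationally. Hence
\[
 H^*(B_n,V^{\otimes n})\simeq H^*(\overline B,U)\otimes H^*(Z,k).
\]
Thus $\sum_jb_j(n)$ is at least the absolute value of the Euler characteristic of $H^*(\overline B,U)$. By Brown's formula \cite{Br}, this Euler characteristic is
\begin{equation}\label{eq:brown}
 \sum_{x}\chi(C(x))\,\tr(x^{-1}|U).
\end{equation}
Here $x$ runs over the conjugacy classes of elements of finite order in $\overline B$, and $\chi(C(x))$ is the orbifold Euler characteristic of the centralizer.

The group $\overline B$ is the fundamental group of the aspherical orbifold of configurations modulo affine transformations. So $\chi(\overline B)=\pm(n-2)!/n!$. An element $x$ of order $l>1$ is a rotation. Its centralizer is the fundamental group of the orbifold of configurations invariant under that rotation, modulo scaling. Such a configuration consists of $i=\lfloor n/l\rfloor$ free orbits and possibly the center, so $\chi(C(x))=\pm1/(li)$.

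Every such $x$ is conjugate to a power of $\delta=\sigma_1\cdots\sigma_{n-1}$ or of $\sigma_1\delta$, which have orders $n$ and $n-1$ in $\overline B$. So there are fewer than $2n$ classes. We have
\[
 \delta(g_1,\dots,g_n)=(pg_np^{-1},g_1,\dots,g_{n-1}),
\]
and $\sigma_1\delta$ acts by the same rule on the last $n-1$ entries, preserving $p$. Suppose that a power $x\neq1$ of one of these elements sends a tuple to its conjugate by some $z\in G$. Then the tuple is determined by $p$, by $z$, and by one entry from each cycle of length $l$. Therefore $x$ fixes at most $|G|^2d^{n/2}$ of the $Z$-orbits in $D^n$. This bounds its trace on $U$. By \eqref{eq:brown},
\[
 \sum_jb_j(n)\geq\frac{d^n}{|G|\,n(n-1)}-2n|G|^2d^{n/2},
\]
which completes the proof.
\end{proof}

\subsection{}
Suppose in addition that $1\notin D$, and that $D$ is stable under $g\mapsto g^i$ for all $i$ prime to $|G|$. We recall the standard passage to finite fields; see \cite[Section 7]{EVW} and \cite[Section 7]{ETW}.

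Consider the $G$-covers of the affine line, not necessarily connected, with exactly $n$ branch points and local monodromy in $D$. They have a coarse moduli scheme $\mathsf H_n$, which is finite \'etale over $\Conf_n$ over $\mathbb Z[1/|G|]$. Its complex points are $\Hur_n/G$. Let $q$ be a prime power prime to $|G|$, let $\ell$ be a prime not dividing $q$, and let $\mathsf Z$ be a union of connected components of $\mathsf H_n\otimes\bF_q$. Write $H^j(\mathsf Z)$ for its geometric $\ell$-adic cohomology, and $\Phi$ for the geometric Frobenius. Then $\dim H^j(\mathsf Z)\leq b_j(n)$ by comparison with characteristic zero, and
\begin{equation}\label{eq:trace}
 \#\mathsf Z(\bF_q)=q^n\sum_j(-1)^j\tr\big(\Phi^{-1}\,|\,H^j(\mathsf Z)\big).
\end{equation}
Since $\mathsf Z$ is smooth, the eigenvalues of $\Phi^{-1}$ on $H^j(\mathsf Z)$ have absolute value at most $q^{-j/2}$, by \cite{De}.

\begin{corollary}\label{cor:count}
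Let $q$ be prime to $|G|$.
\begin{enumerate}
\item If $q\geq d^2$, then $\#\mathsf H_n(\bF_q)\leq q^ne^{o(n)}$.
\item Let $G\subset S_m$ be a non-trivial transitive group, and let $a$ be the least value of $m-\#\{\text{cycles of }g\}$ for $g\neq1$ in $G$. If $q\geq(|G|-1)^2$, the number of degree $m$ extensions of $\bF_q(T)$ with Galois group $G$ and discriminant of norm at most $X$ is $O(X^{1/a+\epsilon})$ for every $\epsilon>0$.
\item Let $q>d^2$ and $\alpha>0$. There are constants $C$ and $\eta<1$ with the following property. If $n\geq\max\{2,1/\alpha\}$, and $\mathsf Z\to\Conf_n$ induces an isomorphism on $H^j$ for all $j\leq\alpha n$, then
\[
 \big|\#\mathsf Z(\bF_q)-(q^n-q^{n-1})\big|\leq C\eta^nq^n .
\]
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{thm:braid}, the $j$-th term of the sum in \eqref{eq:trace} has absolute value at most
\begin{equation}\label{eq:term}
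 C(1+\epsilon)^n(d/\sqrt q)^j,
\end{equation}
and it vanishes for $j>n$. This proves (1).

(2) Take $D=G\setminus\{1\}$. An extension whose finite ramified places have total degree $n$ is tame, and has discriminant of norm at least $q^{an}$. Its Galois closure gives a $G$-cover over $\bF_q$, and hence a point of $\mathsf H_n(\bF_q)$. At most $|G|$ isomorphism classes of covers lie over one point. Now sum the bound (1) over $n\leq(\log_qX)/a$.

(3) The cohomology of $\Conf_n$ lies in degrees $0,1$. So the terms with $j\leq\alpha n$ in \eqref{eq:trace} add up to $\#\Conf_n(\bF_q)=q^n-q^{n-1}$. By \eqref{eq:term}, the other terms add up to $O(\eta^nq^n)$, where $\eta=(1+\epsilon)(d/\sqrt q)^\alpha$. For small $\epsilon$ we have $\eta<1$.
\end{proof}

\begin{remark}
The exponent $1/a$ in (2) is the one predicted by Malle. For large $q$, the theorem of \cite{ETW} is more precise, having a power of $\log X$ in place of $X^\epsilon$. What is gained here is the range of $q$.

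Let $G=A\rtimes\mathbb Z/2$, where $A$ is abelian of odd order and $\mathbb Z/2$ acts by inversion, and let $D$ be the set of involutions. Landesman and Levy \cite{LL} proved the hypothesis of (3), for some $\alpha>0$ and all large $n$, for every geometrically connected component that parametrizes connected covers. They used the resulting point count to compute the Cohen--Lenstra moments over $\bF_q(T)$ for $q$ sufficiently large in terms of $A$. By (3), that point count is valid for every $q>|A|^2$ prime to $2|A|$.
\end{remark}

\end{document}
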